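\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\ez}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\ow}{\overline w}
\newcommand{\uw}{\underline w}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Absolute Minimizers of $L^\infty$-Variational Problems\\ and the Square-Root Dini Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study absolute minimizers for the Hamiltonian $\langle A(x)\xi,\xi\rangle$ in dimension $n\ge2$, with two aims.

First, we determine how much continuity of the diffusion matrix $A$ makes them differentiable. All absolute minimizers for all $A$ with modulus of continuity $\omega$ are of class $C^1$ if and only if $\int_0^1\sqrt{\omega(s)}\,ds/s<\infty$. The same condition is necessary and sufficient for everywhere differentiability, and imposing it at one point gives differentiability at that point. This answers a question of Koskela, Shanmugalingam and Zhou.

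Second, we estimate the modulus of continuity of the gradient. For $A\in C^{0,\beta}$ with $\beta$ below a dimensional constant, absolute minimizers are in $C^{1,\beta/2}_{\rm loc}$, and the exponent $\beta/2$ is optimal.

The positive results use two constant-coefficient theorems from a recent preprint of OpenAI.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a domain. We write $A\in\mathcal A(\Omega)$ if $A$ is a measurable field of symmetric matrices on $\Omega$ whose eigenvalues are locally bounded above and away from zero. Its Hamiltonian is $H(x,\xi)=\langle A(x)\xi,\xi\rangle$, and its \emph{intrinsic distance} is
\[
d_A(x,y)=\sup\{v(x)-v(y):\ v\in C(\Omega)\cap W^{1,2}_{\rm loc}(\Omega),\ H(\cdot,\nabla v)\le1\text{ a.e.}\}.
\]
A Lipschitz function $u$ on an open set $U\Subset\Omega$ is an \emph{absolute minimizer} if
\[
\esssup_V H(\cdot,\nabla u)\le\esssup_V H(\cdot,\nabla v)
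\]
for all open $V\Subset U$ and all Lipschitz $v$ on $\overline V$ that agree with $u$ on $\partial V$. For $A=I_n$ these are the infinity harmonic functions \cite{J}.

Koskela, Shanmugalingam and Zhou \cite{KSZ} proved that absolute minimizers are determined by $d_A$, and that the Dirichlet problem has a unique solution. Their regularity theorem \cite[Theorem 5.1]{KSZ} says that, at a point of continuity of $A$, every sequence of blow-ups of $u$ has a subsequence with a linear limit. The limit may depend on the subsequence. They asked whether $u$ is everywhere differentiable when $A$ is continuous, or even $C^1$. They also gave a discontinuous $A$ with an absolute minimizer that is not $C^1$, and asked whether weak upper semicontinuity of $A$ rules this out.

For $A=I_n$, linearity of blow-ups goes back to \cite{CE,CEG}. In the plane, Savin \cite{S} proved $C^1$-regularity and Evans and Savin \cite{ESa} proved $C^{1,\alpha}$-regularity; see Xu \cite{X} for the exponent $1/3$. Evans and Smart \cite{ESm} proved everywhere differentiability in all dimensions. An October 2026 preprint of OpenAI \cite{OA} establishes interior $C^{1,\alpha}$ estimates for $n\ge3$. For variable $A$, the best result that we know is the everywhere differentiability for $A\in C^{1,1}$, due to Siljander, Wang and Zhou \cite{SWZ}.

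By a \emph{modulus} we mean a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. The deciding condition turns out to be
\begin{equation}\label{dini}
\int_0^1\frac{\sqrt{\omega(s)}}{s}\,ds<\infty .
\end{equation}
Our results, valid for every $n\ge2$, are the following.

\begin{enumerate}
\item[(i)] Let $A$ be measurable. If its oscillation about a point $x$ satisfies \eqref{dini}, then every absolute minimizer is differentiable at $x$; see Theorem \ref{t:point}.

\item[(ii)] If $A$ has a modulus satisfying \eqref{dini}, then every absolute minimizer is $C^1$, with an interior estimate for the gradient. For arbitrary continuous $A$, the linear approximation of \cite{KSZ} holds locally uniformly and with a rate; see Theorem \ref{t:unif}.

\item[(iii)] For every modulus $\omega$ violating \eqref{dini}, there is a scalar matrix $A=aI_n$ with modulus $\omega$ and an absolute minimizer that is not differentiable at the origin; see Theorem \ref{t:ex}.

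\item[(iv)] There is $\alpha=\alpha(n)>0$ such that $A\in C^{0,\beta}$ with $0<\beta<2\alpha$ gives $u\in C^{1,\beta/2}_{\rm loc}$. The exponent $\beta/2$ cannot be increased; see Corollary \ref{c:main}.
\end{enumerate}

Thus the first question of \cite{KSZ} has a positive answer for $C^1$ and for H\"older matrices, and a negative answer for continuous ones. The second has a negative answer. The ordinary Dini condition is not sufficient: the modulus equal to $|\log s|^{-b}$ near $0$ forces differentiability exactly when $b>2$. Our $\alpha$ is not explicit, and we do not determine the best exponent when $\beta\ge2\alpha$.

The proofs of Theorems \ref{t:point} and \ref{t:unif} rest on Lemma \ref{l:key}, an improvement of flatness in thin cylinders for distances that are close to the Euclidean one. A cylinder of aperture $\ez$ tolerates an error of order $\ez^2$ in the distance, while its axis may turn by an angle of order $\ez$ from one scale to the next. This is the origin of the square root. No Aronsson equation is available for such coefficients, so we pass to the limit using only the monotonicity of slopes (Lemma \ref{l:comp}). We then prove a local $C^{1,\sigma}$ estimate for the limit equation (Proposition \ref{p:lim}). The exponent $\beta/2$ requires in addition a change of variable along the axis (Lemma \ref{l:psi}).

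The anisotropic scaling and the limit equation are due to Evans and Savin \cite{ESa}. From \cite{OA} we quote two results, stated below as Theorems \ref{t:OA1} and \ref{t:OA2}. To our knowledge that preprint has not yet been refereed. Our positive results depend on it, whereas Theorem \ref{t:ex} does not. We also borrow from \cite{OA} the device of adding a linear variable. Lemmas \ref{l:slope} and \ref{l:thin} adapt its comparison of slopes and its selection of scales to a single thin cylinder. Three-point inequalities like the one in Lemma \ref{l:comp} were used by Armstrong and Smart \cite{AS}. A similar loss in the exponent occurs for geodesics of H\"older metrics; see Lytchak and Yaman \cite{LY}.

We end with our conventions. Constants $C,c>0$ may change at each occurrence. Points of $\R^{n+1}$ are written $z=(x,t)$, and $e=(0,\dots,0,1)$. For $P\ne0$, $\pi_P$ is the orthogonal projection onto $P^\perp$. For a symmetric matrix $X$ we put $X[\xi]=\langle X\xi,\xi\rangle$, and $|X|$ is its operator norm. Balls are Euclidean unless a distance is named.

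\section{Case $\int_0^1\sqrt{\omega(s)}\,ds/s<\infty$: differentiability}\label{s2}

\begin{thm}\label{t:point}
Let $A\in\mathcal A(\Omega)$, let $u$ be an absolute minimizer on $U$, and let $x\in U$. If the function
$\omega_x(r)=\esssup_{y\in U\cap B(x,r)}|A(y)-A(x)|$
satisfies \eqref{dini}, then $u$ is differentiable at $x$.
\end{thm}

\begin{thm}\label{t:unif}
There is $\alpha=\alpha(n)\in(0,1)$ with the following property. Let $\omega$ be a modulus, and suppose that $\Lambda^{-1}I_n\le A\le\Lambda I_n$ and $|A(x)-A(y)|\le\omega(|x-y|)$ on $B(0,1)$. Let $u$ be an $L$-Lipschitz absolute minimizer on $B(0,1)$. Put
\[
\Phi(\rho)=\rho^\alpha\Big(1+\int_\rho^1\frac{\sqrt{\omega(s)}}{s^{1+\alpha}}\,ds\Big).
\]
Then the following hold with $C=C(n,\Lambda,\omega)$.

{\rm(i)} For $x\in B(0,1/2)$ and $0<\rho\le1/2$ there is $\xi(x,\rho)\in\R^n$ such that
\[
|u(x+h)-u(x)-\xi(x,\rho)\cdot h|\le CL\rho\,\Phi(\rho)\qquad(|h|\le\rho).
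\]

{\rm(ii)} If \eqref{dini} holds, then $u\in C^1(B(0,1/2))$, and for distinct $x,y\in B(0,1/2)$,
\[
|\nabla u(x)-\nabla u(y)|\le CL\Big(\Phi(|x-y|)+\int_0^{|x-y|}\frac{\sqrt{\omega(s)}}s\,ds\Big).
\]
\end{thm}

Observe that $\Phi(\rho)\to0$ as $\rho\to0$ for every modulus. If $\omega(s)=Ms^\beta$ with $\beta<2\alpha$, then $\Phi(\rho)\le C\rho^{\beta/2}$. Hence Theorem \ref{t:unif} and Theorem \ref{t:ex} below give the following.

\begin{cor}\label{c:main}
For $n\ge2$ and a modulus $\omega$, the following are equivalent:

{\rm(i)} $\omega$ satisfies \eqref{dini};

{\rm(ii)} for every $\Omega$ and every $A\in\mathcal A(\Omega)$ with modulus $\omega$, all absolute minimizers are $C^1$;

{\rm(iii)} for every such $A$, all absolute minimizers are everywhere differentiable.

\noindent If $A\in C^{0,\beta}$ with $0<\beta<2\alpha$, then all absolute minimizers are in $C^{1,\beta/2}_{\rm loc}$. For every $\beta\in(0,1]$ there are $A\in C^{0,\beta}$ and an absolute minimizer that is not in $C^{1,\gamma}_{\rm loc}$ for any $\gamma>\beta/2$.
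\end{cor}

To prove the two theorems we need the following result, which we always use in dimension $n+1\ge3$.

\begin{thm}[{\cite[Theorem 1.1]{OA}}]\label{t:OA1}
For $m\ge3$ there are $\alpha_0\in(0,1/3]$ and $C$, depending only on $m$, such that every bounded infinity harmonic function $f$ on $B(0,1)\subset\R^m$ satisfies
\[
\|\nabla f\|_{L^\infty(B(0,1/2))}+[\nabla f]_{C^{0,\alpha_0}(B(0,1/2))}\le C\osc_{B(0,1)}f .
\]
\end{thm}

For a function $f$ on a metric space with distance $d$, set
\[
S_r^\pm f(z)=\frac1r\sup_{d(z,z')\le r}\pm\big(f(z')-f(z)\big).
\]
We say that $f$ has \emph{monotone slopes at $z$ up to $R$} if both $S_r^+f(z)$ and $S_r^-f(z)$ are nondecreasing in $r\in(0,R]$. In that case
\begin{equation}\label{cone}
\pm\big(f(z')-f(z)\big)\le d(z,z')\,S^\pm_Rf(z)\qquad\text{whenever }d(z,z')\le R.
\end{equation}
Let $A$ be measurable and uniformly elliptic on $\R^n$. By comparison with cones, an absolute minimizer on $U$ has monotone slopes for $d_A$ at each $x\in U$, up to any $R<d_A(x,\partial U)$ \cite[Lemmas 4.9 and 4.10]{KSZ}. For the Euclidean distance, this property characterizes infinity harmonic functions among continuous ones \cite{CEG,Cr}.

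A function $f$ on $\overline B(z,r)\subset\R^{n+1}$ is called \emph{$\lambda$-flat at $(z,r)$ with slope $P\neq0$} if
\begin{equation}\label{flat}
|f(z+h)-f(z)-P\cdot h|\le|P|\Big(\lambda r+\frac{|\pi_Ph|^2}r\Big)\qquad(|h|\le r).
\end{equation}
This says that $f$ is within a multiple of $|P|\lambda r$ of an affine function on a cylinder of length $r$ and width $\sqrt\lambda\,r$, with a quadratic allowance outside. The condition weakens as $\lambda$ increases. With the obvious change of slope, it is preserved by rigid motions, dilations and multiplication of $f$ by positive constants. The next lemma is proved in Section \ref{s4}.

\begin{lem}\label{l:key}
There are $\tau\in(0,1/16]$, $\delta_0\in(0,1/10]$ and $C_0\ge1$, depending only on $n$, with the following property. Let $0<\ez\le\delta_0$ and $P\ne0$. Let $d$ be a continuous distance on $\overline B(0,1)\subset\R^{n+1}$ such that
\begin{equation}\label{dist}
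\big|d(z,z')-|z-z'|\big|\le\delta_0\big(\ez^2+|\pi_Pz|^2+|\pi_Pz'|^2\big).
\end{equation}
Suppose that $f\in C(\overline B(0,1))$ has monotone slopes for $d$ up to $1/8$ at each point of $B(0,1/2)$, and is $\ez^2$-flat at $(0,1)$ with slope $P$. Then $f$ is $\ez^2/8$-flat at $(0,\tau)$ with a slope $P'$ satisfying $|P'-P|\le C_0\ez|P|$.
\end{lem}

For a continuous metric, \eqref{dist} can be arranged by controlling the oscillation only across the width of the cylinder. Let $g$ be a field of symmetric matrices on $\R^{n+1}$ with modulus $\omega$, such that $g(0)=I$ and $|g-I|\le1/100$. Let $d_g$ be its Riemannian distance. For a unit vector $\nu$, put $a_\nu(s)=(g(s\nu)[\nu])^{1/2}$, let $\varphi_\nu$ be the inverse of $s\mapsto\int_0^sa_\nu$, and set
\[
\Psi_\nu(h)=\pi_\nu h+\varphi_\nu(h\cdot\nu)\,\nu .
\]
This is a $C^1$ diffeomorphism of $\R^{n+1}$ that fixes $0$, and
\begin{equation}\label{dpsi}
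|D\Psi_\nu(h)-I|\le\min\{1/10,\,C\omega(|h|)\}.
\end{equation}

\begin{lem}\label{l:psi}
There is an absolute constant $C$ with the following property. If $0<\ez\le1$, $0<\delta\le1/C$ and $\omega(\ez r)\le\delta\ez^2$, then for $h,h'\in\overline B(0,r)$:

{\rm(i)} $\big|d_g(\Psi_\nu h,\Psi_\nu h')-|h-h'|\big|\le C\delta\big(\ez^2r+r^{-1}|\pi_\nu h|^2+r^{-1}|\pi_\nu h'|^2\big)$;

{\rm(ii)} $|\Psi_\nu h-\Psi_{\nu'}h|\le CK\delta\ez^2r$ whenever $|\nu'|=1$, $K\ge1$ and $|\nu-\nu'|\le K\ez$.
\end{lem}

\begin{proof}
By scaling, take $r=1$. Concavity gives $\omega(s)\le\delta\ez(\ez+s)$ for all $s\ge0$.

(i) Write $\pi=\pi_\nu$, and let $\tilde g$ be the pull-back of $g$ by $\Psi_\nu$. At a point $z$ with $t=z\cdot\nu$, and for a vector $\xi$,
\[
\tilde g(z)[\xi]=g(\Psi_\nu z)\big[\pi\xi+\varphi_\nu'(t)(\xi\cdot\nu)\nu\big].
\]
We have $\varphi_\nu'(t)^2\,g(\varphi_\nu(t)\nu)[\nu]=1$ and $|\Psi_\nu z-\varphi_\nu(t)\nu|=|\pi z|$. Expanding the quadratic form therefore gives, for $|z|\le4$,
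\[
\big|\tilde g(z)[\xi]^{1/2}-|\xi|\big|\le C\omega(|\pi z|)|\xi|+C\omega(|z|)|\pi\xi|\le C\delta\ez\big((\ez+|\pi z|)|\xi|+|\pi\xi|\big).
\]
In computing the $\tilde g$-distance from $h$ to $h'$, it suffices to use curves $\gamma$ of Euclidean length $\ell\le3$. Let $\tilde\ell$ be the $\tilde g$-length of such a curve, and put $V=\int|\pi\dot\gamma|$. Then $|\pi\gamma|\le|\pi h|+V$, and Minkowski's inequality gives
\[
V^2\le\ell^2-|(h-h')\cdot\nu|^2\le5(\ell-|h-h'|)+|\pi(h-h')|^2 .
\]
Consequently
\[
|\tilde\ell-\ell|\le C\delta\ez(\ez+|\pi h|+V)\le C\delta\big(\ez^2+|\pi h|^2+|\pi h'|^2\big)+C\delta(\ell-|h-h'|).
\]
The segment gives the upper bound in (i). When $C\delta\le1$, the same inequality gives the lower bound for every $\gamma$.

(ii) For $|s|\le2$ we have
\[
|a_\nu(s)-a_{\nu'}(s)|\le C\omega(2K\ez)+C\omega(2)K\ez\le CK\delta\ez^2 .
\]
Put $\theta_\nu(t)=\varphi_\nu(t)-t$. On $[-1,1]$ it follows that $|\theta_\nu-\theta_{\nu'}|\le CK\delta\ez^2$, while $|\theta_{\nu'}|+|\theta_{\nu'}'|\le C\delta\ez$. Since $\Psi_\nu h=h+\theta_\nu(h\cdot\nu)\nu$, the triangle inequality yields (ii).
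\end{proof}

\begin{proof}[Proof of Theorems \ref{t:point} and \ref{t:unif}]
We treat the theorems together, as cases (a) and (b) respectively. The proof has five steps.

\smallskip
{\it Step 1: normalization.} After an affine change of variables and a normalization of $u$, we may assume that $x=0$, $A(0)=I_n$, $u(0)=0$, and that $u$ is a $1$-Lipschitz absolute minimizer on a ball $B(0,r_*)$ on which $|A-I_n|\le1/200$. We redefine $A$ outside this ball.

In case (a), put $A=I_n$ outside and let $\omega(r)=\esssup_{B(0,r)}|A-I_n|$. This function satisfies \eqref{dini}.

In case (b), compose $A$ with the nearest point projection onto $\overline B(0,r_*)$. After multiplying $\omega$ by a constant, both $A$ and $g=A^{-1}\oplus1$ have modulus $\omega$. Here $r_*$ depends only on $\Lambda$ and $\omega$.

On $\R^{n+1}$ define
\[
\hat u(y,t)=u(y)+t,\qquad d\big((y,t),(y',t')\big)=\big(d_A(y,y')^2+|t-t'|^2\big)^{1/2}.
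\]
Then
\[
S_r^\pm\hat u(y,t)=\max_{0\le\theta\le1}\big(\theta\,S^\pm_{\theta r}u(y)+\sqrt{1-\theta^2}\big),
\]
so $\hat u$ inherits monotone slopes from $u$. Moreover,
\begin{equation}\label{dA}
\big|d(z,z')-|z-z'|\big|\le\min\{\omega(3r),1/200\}\,|z-z'|\qquad(z,z'\in\overline B(0,r)).
\end{equation}
It suffices to check this for $d_A$. For the upper bound, integrate the gradient bound of a competitor on the convex set $B(0,r)$. For the lower bound, use a multiple of $\min\{|\cdot-y|,2r\}$ as a competitor.

In case (b), $d_A$ is the Riemannian distance of the continuous metric $A^{-1}$. Indeed, competitors can be mollified, and the Riemannian distance from a point is itself a competitor. Hence $d=d_g$, and we use the maps $\Psi_\nu$ defined above. In case (a), let $\Psi_\nu$ be the identity.

In both cases the following holds for $\ez\le1/10$:
\begin{equation}\label{Pbd}
\text{if $\hat u\circ\Psi_\nu$ is $\ez^2$-flat at $(0,r)$ with slope $P$, then }1/2\le|P|\le2 .
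\end{equation}
To see this, test \eqref{flat} with $h=\ez rP/|P|$ and with $h=\ez re$. Then use \eqref{dpsi}, the Lipschitz bound $\sqrt2$ for $\hat u$, and $\partial_t\hat u=1$.

\smallskip
{\it Step 2: the first scale.} Let $R_j\to0$. A subsequence of $\hat u(R_j\,\cdot)/R_j$ converges locally uniformly to a Lipschitz function on $\R^{n+1}$. By \eqref{dA}, the limit has monotone slopes for the Euclidean distance, so it is infinity harmonic. Theorem \ref{t:OA1} on large balls shows that it is linear, and its $t$-derivative is $1$. In case (b), this argument also applies when $A$ and $u$ vary with $j$ within the normalized class.

Fix a small $\delta=\delta(n)>0$, to be specified in Step 3, and put $\ez_0=\delta_0$. By the preceding paragraph and \eqref{dpsi}, there are $r_0\le r_*/8$ and $P_0$ such that $\omega(3r_0)\le\delta\ez_0^2$ and $\hat u\circ\Psi_{P_0/|P_0|}$ is $\ez_0^2$-flat at $(0,r_0)$ with slope $P_0$. In case (b), $r_0$ depends only on $n$, $\Lambda$ and $\omega$.

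\smallskip
{\it Step 3: iteration.} Put $r_k=\tau^kr_0$, and define
\[
\ez_{k+1}=\max\Big\{\frac{\ez_k}2,\ \sqrt{\omega(s_k)/\delta}\Big\},\qquad
s_k=\begin{cases}3r_{k+1}&\text{in case (a)},\\ \ez_kr_{k+1}&\text{in case (b)}.\end{cases}
\]
By induction, $\ez_k/2\le\ez_{k+1}\le\ez_k$. Also $\omega(3r_k)\le\delta\ez_k^2$ in case (a), and $\omega(\ez_kr_k)\le\delta\ez_k^2$ in case (b).

We claim that there are $P_k$, with $\nu_k=P_k/|P_k|$, such that $f_k=\hat u\circ\Psi_{\nu_k}$ is $\ez_k^2$-flat at $(0,r_k)$ with slope $P_k$, and
\begin{equation}\label{drift}
|P_{k+1}-P_k|\le2C_0\ez_k .
\end{equation}
Suppose that $P_k$ has been found. On $\overline B(0,1)$ consider the function $f_k(r_k\,\cdot)/r_k$ and the distance $r_k^{-1}d(\Psi_{\nu_k}(r_kz),\Psi_{\nu_k}(r_kz'))$. If $\delta$ is small, this distance satisfies \eqref{dist} with $\ez=\ez_k$, by \eqref{dA} in case (a) and by Lemma \ref{l:psi}(i) in case (b). On all of $\R^{n+1}$ it is within a factor $2$ of the Euclidean distance. Its balls of radius $1/8$ centered in $B(0,1/2)$ therefore lie in $B(0,1)$, and the slopes are monotone.

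Lemma \ref{l:key} and \eqref{Pbd} give $P_{k+1}$ satisfying \eqref{drift}, such that $f_k$ is $\ez_k^2/8$-flat at $(0,r_{k+1})$ with slope $P_{k+1}$. Also $|\nu_{k+1}-\nu_k|\le2C_0\ez_k$. For small $\delta$, Lemma \ref{l:psi}(ii) gives
\[
|f_{k+1}-f_k|\le CC_0\delta\ez_k^2r_k\le\tfrac18|P_{k+1}|\,\ez_k^2r_{k+1}\qquad\text{on }\overline B(0,r_{k+1});
\]
in case (a) the left side vanishes. Thus $f_{k+1}$ is $\ez_k^2/4$-flat, and hence $\ez_{k+1}^2$-flat, at $(0,r_{k+1})$. This proves the claim.

Put $\rho_k=\ez_kr_k$, so that $\tau/2\le\rho_{k+1}/\rho_k\le\tau$. From \eqref{flat}, \eqref{dpsi} and \eqref{Pbd} we obtain
\begin{equation}\label{ball}
|\hat u(h)-P_k\cdot h|\le4\ez_k\rho_k+C\omega(\rho_k)\rho_k\le C\ez_k\rho_k\qquad(|h|\le\rho_k).
\end{equation}

\smallskip
{\it Step 4: case {\rm(a)}.} We have $\ez_{k+1}\le\ez_k/2+C\sqrt{\omega(3r_{k+1})}$, so \eqref{dini} gives $\sum_k\ez_k<\infty$. By \eqref{drift}, $P_k$ converges to some $P$. For $\rho_{k+1}<|h|\le\rho_k$, \eqref{ball} gives
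\[
|\hat u(h)-P\cdot h|\le(C\ez_k+|P_k-P|)\,|h| .
\]
Hence $\hat u$, and so $u$, is differentiable at $0$. This proves Theorem \ref{t:point}.

\smallskip
{\it Step 5: case {\rm(b)}.} Define $\alpha$ by $(\tau/2)^\alpha=1/2$. Then $2^{i-k}\le(\rho_k/\rho_i)^\alpha$ for $i\le k$. Iterating $\ez_{k+1}\le\ez_k/2+C\sqrt{\omega(\tau\rho_k)}$, we get
\[
\ez_k\le C\rho_k^\alpha\Big(\rho_0^{-\alpha}+\sum_{i<k}\rho_i^{-\alpha}\sqrt{\omega(\tau\rho_i)}\Big)\le C\Phi(\rho_k).
\]
In the last step we compared the $i$-th term with the integral over $[\tau\rho_i,\rho_i]\subset[\rho_{i+1},\rho_i]$. Since $\Phi(\rho)/\rho^\alpha$ is nonincreasing, \eqref{ball} proves (i) for small $\rho$. For the remaining $\rho$, take $\xi(x,\rho)=0$.

By (i), $|\xi(x,\rho)-\xi(x,\rho/2)|\le CL(\Phi(\rho)+\Phi(\rho/2))$. By Fubini's theorem,
\[
\sum_{k\ge0}\Phi(2^{-k}\rho)\le C\int_0^\rho\Phi(s)\frac{ds}s=\frac C\alpha\Big(\Phi(\rho)+\int_0^\rho\frac{\sqrt{\omega(s)}}s\,ds\Big).
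\]
Assume \eqref{dini}. Then $u$ is differentiable at $x$, and $|\nabla u(x)-\xi(x,\rho)|$ is at most $CL$ times the right side. If $\rho=|x-y|\le1/4$, comparing the two approximations on $B(y,\rho)$ gives $|\xi(x,2\rho)-\xi(y,\rho)|\le CL\Phi(\rho)$. This proves (ii), the case $|x-y|>1/4$ being trivial.
\end{proof}

\section{Case $\int_0^1\sqrt{\omega(s)}\,ds/s=\infty$, and sharpness of the estimate}\label{s3}

\begin{thm}\label{t:ex}
Let $n\ge2$ and let $\omega\not\equiv0$ be a modulus. There are $a:\R^n\to[1/2,2]$ with modulus $\omega$, and a Lipschitz function $u$ on $\R^n$, smooth away from $0$, such that $u$ is an absolute minimizer for $A=aI_n$ on every bounded open set and the following hold.

{\rm(i)} If \eqref{dini} fails, then each function $x_1\cos\theta+x_2\sin\theta$, $\theta\in\R$, is a blow-up limit of $u$ at $0$. In particular, $u$ is not differentiable at $0$.

{\rm(ii)} If \eqref{dini} holds, then $u$ is differentiable at $0$, and there are nonzero points $y_k\to0$ with
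\[
|\nabla u(y_k)-\nabla u(0)|\ge c\int_0^{|y_k|}\frac{\sqrt{\omega(s)}}s\,ds .
\]
\end{thm}

\begin{proof}
We turn the gradient by a small angle inside each of a nested sequence of thin cylinders, and then choose $a$ so that $H(\cdot,\nabla u)=1$.

\smallskip
{\it Step 1: the cylinders.} For a small $\kappa>0$ and $k\ge0$, put
\[
\rho_k=25^{-k},\qquad\ez_k=\kappa\sqrt{\omega(\rho_k)}\le1,\qquad r_k=\rho_k/\ez_k,\qquad\theta_k=\sum_{i<k}\ez_i .
\]
Let $\nu_k=(\cos\theta_k,\sin\theta_k,0,\dots,0)$ and
\[
Z_k=\{x\in\R^n:\ |x\cdot\nu_k|\le r_k,\ |\pi_{\nu_k}x|\le\rho_k\}.
\]
Concavity gives $\ez_{k+1}\ge\ez_k/5$, so $r_{k+1}\le r_k/5$. For $x\in Z_{k+1}$ we therefore have
\[
|x\cdot\nu_k|\le2r_{k+1}\le\tfrac25r_k,\qquad|\pi_{\nu_k}x|\le\rho_{k+1}+\ez_kr_{k+1}\le\tfrac6{25}\rho_k .
\]
Thus $Z_{k+1}$ lies in the interior of $\frac12Z_k$, and the cylinders shrink to $0$.

\smallskip
{\it Step 2: the functions $u$ and $a$.} Fix $\chi\in C_c^\infty(-1,1)$ with $\chi=1$ on $[-1/2,1/2]$. Set
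\[
\phi_k(x)=\chi\Big(\frac{x\cdot\nu_k}{r_k}\Big)\chi\Big(\frac{|\pi_{\nu_k}x|}{\rho_k}\Big)(\nu_{k+1}-\nu_k)\cdot x,\qquad u_k(x)=\nu_0\cdot x+\sum_{i<k}\phi_i(x).
\]
By induction, $u_k(x)=\nu_k\cdot x$ near $Z_k$. The component of $\nu_{k+1}-\nu_k$ along $\nu_k$ is $O(\ez_k^2)$, and its orthogonal component is $O(\ez_k)$. Hence
\[
\phi_k(x)=\ez_k^2r_k\,\psi_k\big(\pi_{\nu_k}x/\rho_k,\ x\cdot\nu_k/r_k\big),
\]
with $\psi_k$ bounded in $C^2$ uniformly in $k$. In particular $|\phi_k|\le C\ez_k\rho_k$, so $u_k$ converges uniformly to a function $u$. Near any nonzero point the sequence is eventually constant.

Put $m_k=|\nu_k+\nabla\phi_k|^2-1=2\nu_k\cdot\nabla\phi_k+|\nabla\phi_k|^2$. Then
\[
|m_k|\le C\ez_k^2,\qquad|\nabla m_k|\le C\ez_k^2/\rho_k,\qquad|\nabla u_k|^2=1+\sum_{i<k}m_i .
\]
By concavity of $\omega$,
\[
|m_k(x)-m_k(y)|\le C\kappa^2\omega(\rho_k)\min\{1,|x-y|/\rho_k\}\le C\kappa^2\omega(|x-y|).
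\]
The function $m_k$ vanishes outside $Z_k\setminus\frac12Z_k$, and these sets are pairwise disjoint. Therefore, for small $\kappa$, the function $a=(1+\sum_km_k)^{-1}$ has values in $[1/2,2]$ and has modulus $\omega$. The functions $a_k=|\nabla u_k|^{-2}$ also have values in $[1/2,2]$, and they converge uniformly to $a$. Thus $u$ is Lipschitz, and $a|\nabla u|^2=1$ away from $0$.

\smallskip
{\it Step 3: absolute minimality.} Let $V$ be bounded and open, let $v$ be Lipschitz on $\overline V$ with $v=u$ on $\partial V$, and put $\mu^2=\esssup_Va|\nabla v|^2$. We must show that $\mu\ge1$.

Fix $y\in V$. Along the integral curve of $a_k\nabla u_k$ through $y$, the function $u_k$ grows at unit rate, and the speed is $\sqrt{a_k}$. The curve therefore has first exit points $y_\pm\in\partial V$ in the two directions. The time between them is
\[
T=u_k(y_+)-u_k(y_-)\ge\dist(y,\partial V).
\]
Since $|\nabla v|\le\mu/\sqrt a$ a.e.\ and $a$ is continuous,
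\[
T-2\|u-u_k\|_\infty\le v(y_+)-v(y_-)\le\mu\,T\sup\sqrt{a_k/a}.
\]
Dividing by $T$ and letting $k\to\infty$ gives $\mu\ge1$.

\smallskip
{\it Step 4: behavior at the origin.} Since $B(0,\rho_k)\subset Z_k$,
\[
|u(x)-\nu_k\cdot x|\le\sum_{i\ge k}|\phi_i(x)|\le C\ez_k\rho_k\qquad(|x|\le\rho_k).
\]
The same bound with $k-l$ in place of $k$, for fixed $l$, shows that $u(\rho_kx)/\rho_k-\nu_k\cdot x\to0$ locally uniformly.

If \eqref{dini} fails, then $\sum\ez_k=\infty$ while $\ez_k\to0$. So $\theta_k$ accumulates at every angle modulo $2\pi$, which gives (i).

If \eqref{dini} holds, then $\nu_k$ converges and $\nabla u(0)=\lim\nu_k$. Choose $y_k\perp\nu_k$ with $|y_k|=\rho_k$. Then $\nabla u(y_k)=\nu_k$, and for large $k$,
\[
|\nu_k-\nabla u(0)|\ge\frac12\sum_{i\ge k}\ez_i\ge c\int_0^{\rho_k}\frac{\sqrt{\omega(s)}}s\,ds .\qedhere
\]
\end{proof}

\section{Improvement of flatness for rough distances}\label{s4}

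In this section we prove Lemma \ref{l:key}. For $\eta>0$ and a function $f$ on a subset of $\R^{n+1}$, put
\[
f^\eta(x,t)=\eta^{-2}\big(f(\eta x,t)-t\big).
\]
A direct computation shows that $f$ is infinity harmonic exactly when $f^\eta$ is a viscosity solution of
\[
\cF_\eta[v]:=D^2v\big[(\nabla_xv,\,1+\eta^2v_t)\big]=0 .
\]
Here a subsolution satisfies $\cF_\eta[\phi]\ge0$ wherever a test function $\phi$ touches it from above. The \emph{limit equation} is $\cF_0[v]=0$. It is invariant under $v\mapsto bv(x,bt)$ for $b>0$, and under $v\mapsto-v(x,-t)$.

We record how \eqref{flat} transforms. Let $P=(\eta p,1+\eta^2q)$, $h=(\eta y,s)$, $z=(x,t)$ and $\hat z=(\eta x,t)$. For $p,q,s,\kappa$ bounded and $R$ fixed,
\begin{align}
\eta^{-2}\big(f(\hat z+h)-f(\hat z)-P\cdot h\big)&=f^\eta(z+(y,s))-f^\eta(z)-p\cdot y-qs,\label{tr1}\\
\eta^{-2}|P|\Big(\kappa\eta^2R+\frac{|\pi_Ph|^2}R\Big)&=\kappa R+\frac{|y-sp|^2}R+O(\eta^2)(1+|y|^2).\label{tr2}
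\end{align}
For \eqref{tr2}, note that $\pi_Ph=\pi_Ph'$, where $h'=\big(\eta y-\eta sp/(1+\eta^2q),\,0\big)$. Moreover $|P|=1+O(\eta^2)$ and $|h'\cdot P|\le\eta|p||h'|$.

We need two facts. The proof of the first is postponed to Section \ref{s5}.

\begin{prop}\label{p:lim}
There are $\sigma\in(0,1)$ and $C$, depending only on $n$, with the following property. Let $v$ be a continuous viscosity solution of $\cF_0[v]=0$ in a neighborhood of $Z=\{|x|\le1,\ |t|\le1\}$, with $|v|\le1$ on $Z$. Then there are $p,q$ with $|p|+|q|\le C$ such that
\[
|v(z)-v(0)-p\cdot x-qt|\le C|z|^{1+\sigma}\qquad(z=(x,t)\in Z).
\]
\end{prop}

\begin{lem}\label{l:comp}
Let $\ez_j,\delta_j\to0$. Suppose that $d_j$ and $f_j$ satisfy the hypotheses of Lemma \ref{l:key} with $P=e$, $\ez=\ez_j$, $f_j(0)=0$, and $\delta_j$ in place of $\delta_0$ in \eqref{dist}. Then a subsequence of $w_j=f_j^{\ez_j}$ converges locally uniformly in $\R^n\times(-1/2,1/2)$ to a continuous viscosity solution of $\cF_0[v]=0$.
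\end{lem}

\begin{proof}
Flatness gives $|w_j(x,t)|\le1+|x|^2$. By compactness of $\Gamma$-convergence \cite[Theorem 8.5 and Proposition 8.1]{DM}, applied to $w_j$ and $-w_j$, we may pass to a subsequence with the following property. There are a lower semicontinuous $\uw$ and an upper semicontinuous $\ow$ on $\R^n\times(-1,1)$ such that
\[
\uw(z)\le\liminf_jw_j(z_j)\le\limsup_jw_j(z_j)\le\ow(z)\qquad\text{whenever }z_j\to z,
\]
and each of $\uw(z)$, $\ow(z)$ equals $\lim_jw_j(z_j)$ for some $z_j\to z$.

\smallskip
{\it Step 1: a three-point inequality.} We claim that, for $|t|<1/2$ and $0<r<R\le1/8$,
\begin{equation}\label{three}
\ow(x',t+r)-\frac{|x'-x|^2}{2r}\le\Big(1-\frac rR\Big)\uw(x,t)+\frac rR\sup_y\Big(\ow(y,t+R)-\frac{|y-x|^2}{2R}\Big).
\end{equation}
Choose $z_j=(x_j,t_j)\to(x,t)$ realizing $\uw(x,t)$, and $z_j'\to(x',t+r)$ realizing $\ow(x',t+r)$. Let $\hat z_j=(\ez_jx_j,t_j)$, and define $\hat z_j'$ likewise. By \eqref{dist},
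\[
d_j(\hat z_j,\hat z_j')=t_j'-t_j+\ez_j^2\Big(\frac{|x'-x|^2}{2r}+o(1)\Big).
\]
Hence \eqref{cone} gives
\begin{equation}\label{low}
\liminf_j\frac{S_R^+f_j(\hat z_j)-1}{\ez_j^2}\ge\frac1r\Big(\ow(x',t+r)-\uw(x,t)-\frac{|x'-x|^2}{2r}\Big).
\end{equation}
Let $(\ez_jy_j,s_j)$ attain the supremum in $S_R^+f_j(\hat z_j)$. Put $E_j=\delta_j\ez_j^2(1+|x_j|^2+|y_j|^2)$; then $E_j\to0$, because $\ez_j|y_j|\le1$. By \eqref{dist}, this point is within Euclidean distance $R+E_j$ of $\hat z_j$. Therefore
\[
s_j-t_j=R+E_j-\frac{\ez_j^2|y_j-x_j|^2}{2(R+E_j)}-b_j\qquad\text{for some }b_j\ge0,
\]
and so
\[
R\,\frac{S_R^+f_j(\hat z_j)-1}{\ez_j^2}=w_j(y_j,s_j)-w_j(z_j)-\frac{|y_j-x_j|^2}{2(R+E_j)}+\delta_j(1+|x_j|^2+|y_j|^2)-\frac{b_j}{\ez_j^2}.
\]
The left side is bounded below, by \eqref{low}. On the right, $w_j(y_j,s_j)\le1+|y_j|^2$, and $2(R+E_j)\le1/3$ for large $j$. It follows that $y_j$ is bounded and $b_j=O(\ez_j^2)$. In particular $s_j\to t+R$. Passing to the limit along a subsequence on which $y_j$ converges, and comparing with \eqref{low}, we obtain \eqref{three}.

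\smallskip
{\it Step 2: continuity.} Fix $z_0=(x_0,t_0)$ with $|t_0|<1/2$. Taking $R=1/8$ in \eqref{three} gives, for small $r$ and all $y$,
\begin{equation}\label{hl}
\ow(y,t_0+r)\le\uw(z_0)+\frac{|y-x_0|^2}{2r}+C(z_0)\,r .
\end{equation}
Next apply \eqref{three} at $(x_0,t_0-r)$ with $x'=x_0$ and $R=2r$:
\[
2\ow(z_0)\le\ow(x_0,t_0-r)+\sup_y\Big(\ow(y,t_0+r)-\frac{|y-x_0|^2}{4r}\Big).
\]
By the quadratic bound on $\ow$, the supremum is attained at points $y_r\to x_0$. Estimate one half of $\ow(y_r,t_0+r)$ by \eqref{hl}, and the other half by upper semicontinuity. The quadratic terms cancel, so the supremum is at most $\frac12(\ow(z_0)+\uw(z_0))+o(1)$. Letting $r\to0$ gives $\ow(z_0)\le\uw(z_0)$. Thus $v=\ow=\uw$ is continuous for $|t|<1/2$, and $w_j\to v$ locally uniformly there.

\smallskip
{\it Step 3: the equation.} Let $\phi\in C^2$ touch $v$ from above at $z_0$. Put $p=\nabla_x\phi(z_0)$ and $\xi=(p,1)$. Apply \eqref{three} at $z_0-r\xi$ with $x'=x_0$ and $R=2r$, and write $y=x_0+rp+k$. This gives
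\[
2v(z_0)\le v(z_0-r\xi)+\sup_k\Big(v\big(z_0+r\xi+(k,0)\big)-p\cdot k-\frac{|k|^2}{4r}\Big).
\]
The maximizing $k$ tends to $0$ with $r$, so we may replace $v$ by $\phi$. For small $k$,
\[
\phi\big(z_0+r\xi+(k,0)\big)\le\phi(z_0+r\xi)+p\cdot k+Cr|k|+C|k|^2 .
\]
Hence $2\phi(z_0)\le\phi(z_0-r\xi)+\phi(z_0+r\xi)+O(r^3)$, which yields $D^2\phi(z_0)[\xi]\ge0$. The same argument for $-f_j(x,-t)$, with the reflected distances, shows that $v$ is a supersolution.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:key}]
We first choose $\tau$ and $C_0$. Let $v$ be any continuous solution of the limit equation in $\R^n\times(-1/2,1/2)$ with $v(0)=0$ and $|v|\le1+|x|^2$. Proposition \ref{p:lim}, applied to $\frac14v(x,t/4)$, gives $p,q$ with $|p|+|q|\le C_0=C_0(n)$ and
\[
|v-p\cdot x-qt|\le C\big(|z|^{1+\sigma}+|x|^2\big)\qquad(|t|\le1/4).
\]
For $|t|\le\tau$ and $y=x-tp$, the right side is at most $C(\tau^{1+\sigma}+|y|^{1+\sigma}+|y|^2)$. By Young's inequality we can fix $\tau=\tau(n)\le1/16$ such that
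\begin{equation}\label{vfit}
|v-p\cdot x-qt|\le\frac\tau{16}+\frac{|x-tp|^2}{2\tau}\qquad(|t|\le\tau,\ x\in\R^n).
\end{equation}

Suppose that no $\delta_0$ works with these $\tau$ and $C_0$. After normalizing so that $P=e$ and $f(0)=0$, we obtain counterexamples $f_j,d_j,\ez_j$ as in Lemma \ref{l:comp}. Let $v$ be the limit of $w_j$, and let $p,q$ be as in \eqref{vfit}.

For $|x|$ larger than a fixed constant, the bound $|w_j|\le1+|x|^2$ shows that $w_j$ satisfies \eqref{vfit} wherever it is defined. For the remaining $x$, it satisfies \eqref{vfit} up to a uniform error $o(1)$. By \eqref{tr1} and \eqref{tr2}, for large $j$ the function $f_j$ is then $\ez_j^2/8$-flat at $(0,\tau)$ with slope $P'=(\ez_jp,1+\ez_j^2q)$. Since $|P'-e|\le C_0\ez_j$, this is a contradiction.
\end{proof}

\section{Local regularity for the limit equation}\label{s5}

It remains to prove Proposition \ref{p:lim}. We use the following theorem.

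\begin{thm}[{\cite[Section 3, Liouville Theorem]{OA}}]\label{t:OA2}
Let $v\in C(\R^n\times\R)$ be a viscosity solution of $\cF_0[v]=0$, and let $M<\infty$. Suppose that for every $z$ and every $R>0$ there are $p\in\R^n$ and $q\in\R$ such that
\[
|v(z+(y,s))-v(z)-p\cdot y-qs|\le MR\qquad\text{whenever }|s|\le R,\ |y-sp|\le R .
\]
Then $v$ is affine.
\end{thm}

Its hypothesis includes arbitrarily small scales, where we have no such information on the solution in Proposition \ref{p:lim}. We therefore first prove an estimate for infinity harmonic functions in thin cylinders, and then approximate $v$ by such functions.

\begin{lem}\label{l:slope}
{\rm(i)} If $f$ is $\mu$-flat at $(z,r)$ with each of the slopes $P$ and $P'$, and $0<\mu\le1/64$, then
\[
|P-P'|\le6\sqrt\mu\,|P|,\qquad|(P-P')\cdot P|\le C\mu|P|^2 .
\]

{\rm(ii)} Let $f$ be $\lambda$-flat at $(z,r)$ with slope $P$. With the same slope, it is $(\lambda r/r')$-flat at $(z,r')$ for $r'\le r$. If $|h_0|,r'\le r/2$, it is $\mu$-flat at $(z+h_0,r')$ with $\mu=(2\lambda r+3|\pi_Ph_0|^2/r)/r'$.
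\end{lem}

\begin{proof}
Testing with $|h|=\sqrt\mu\,r$ gives $|P-P'|\le2\sqrt\mu(|P|+|P'|)$, and hence the first inequality in (i). For the second, test with $h=rP/|P|$, for which $\pi_Ph=0$ and $|\pi_{P'}h|\le6\sqrt\mu\,r$. The first assertion of (ii) is immediate. The second follows by subtracting \eqref{flat} at $h_0$ from \eqref{flat} at $h_0+h$.
\end{proof}

\begin{lem}\label{l:thin}
There are $\gamma,\ez_*\in(0,1)$ and $C_1$, depending only on $n$, with the following property. Let $0<\ez\le\ez_*$. Suppose that $f:\R^{n+1}\to\R$ satisfies $|f(x,t)-t|\le\ez^2$ everywhere, and is infinity harmonic in $T_\ez=\{|x|<\ez,\ |t|<1\}$. Then $f$ is $C_1\ez^2r^\gamma$-flat at $(0,r)$ for every $r\in(0,1]$.
\end{lem}

\begin{proof}
{\it Step 1: crude bounds.} Let $b(z,r)$ be the infimum of those $\lambda>0$ for which $f$ is $\lambda$-flat at $(z,r)$ with some slope. The slope $e$ gives
\begin{equation}\label{b1}
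b(z,r)\le2\ez^2/r .
\end{equation}
Let $z\in\frac12T_\ez$. Theorem \ref{t:OA1} on $B(z,\ez/2)$ gives $[\nabla f]_{C^{0,\alpha_0}(B(z,\ez/4))}\le C\ez^{-\alpha_0}$. Taking difference quotients with step $\ez^{3/2}$, we find $|\nabla f(z)-e|\le C\ez^{\alpha_0/2}\le1/2$ for small $\ez$. Hence
\begin{equation}\label{b2}
b(z,r)\le C(r/\ez)^{\alpha_0}\qquad(r\le\ez/8).
\end{equation}
Together, \eqref{b1} and \eqref{b2} give $b(z,r)\le C\ez^{\alpha_0/2}$ for all $r>0$.

\smallskip
{\it Step 2: choice of a point and a scale.} Suppose that the lemma is false. For $z=(x,t)\in\frac12T_\ez$, put $D(z)=\min\{\frac12-|x|/\ez,\ \frac12-|t|\}$. Then for every large $j$ there are $\ez=\ez_j\le1/j$ and $f=f_j$ such that
\[
Q_j:=\sup_{z\in\frac12T_\ez,\ 0<r\le1}\frac{D(z)^4\,b(z,r)}{\ez_j^2\,r^{1/j}}\ge j .
\]
By Step 1, $Q_j<\infty$. Choose $(z_j,r_j)$ at which the quotient is at least $Q_j/2$. Define $\eta_j>0$ by $\eta_j^2=b(z_j,r_j)$. Step 1 gives $\eta_j\to0$, and \eqref{b1} gives
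\[
\eta_j\le\sqrt2\,\ez_j/\sqrt{r_j},\qquad r_j^2\le4D(z_j)^4/Q_j .
\]
In particular $\sqrt{r_j}=o(D(z_j))$.

Let $P_j$ be a slope with which $f_j$ is $2\eta_j^2$-flat at $(z_j,r_j)$, and let $\nu_j=P_j/|P_j|$. Lemma \ref{l:slope}(i), with $\mu=4\ez_j^2/r_j$ and the slopes $e$ and $P_j$, gives $|\nu_j-e|\le C\ez_j/\sqrt{r_j}$. This bound is trivial if $\mu>1/64$. Choose a rotation $O_j$ with $O_je=\nu_j$, and put
\[
F_j(h)=\frac{f_j(z_j+r_jO_jh)-f_j(z_j)}{r_j|P_j|},\qquad v_j=F_j^{\eta_j}.
\]
Then $F_j$ is $2\eta_j^2$-flat at $(0,1)$ with slope $e$.

Let $(x,t)$ range over a compact set $K$. The vector $r_jO_j(\eta_jx,t)$ has last coordinate $O(r_j)$, and its other coordinates are $O(\ez_j\sqrt{r_j})$. Hence the point $z'=z_j+r_jO_j(\eta_jx,t)$ lies in $\frac12T_{\ez_j}$ for large $j$, and $D(z')/D(z_j)\to1$ uniformly on $K$. For fixed $R>0$ and large $j$, the definition of $Q_j$ now gives
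\[
b(z',Rr_j)\le2\eta_j^2R^{1/j}\big(D(z_j)/D(z')\big)^4<3\eta_j^2 .
\]
Thus, for large $j$, the function $v_j$ solves $\cF_{\eta_j}=0$ near $K$, and
\begin{equation}\label{allfit}
F_j\text{ is $3\eta_j^2$-flat at }((\eta_jx,t),R)\text{ for all }(x,t)\in K.
\end{equation}

\smallskip
{\it Step 3: the limit.} The slopes in \eqref{allfit} have the form $(\eta_jp,1+\eta_j^2q)$, with $|p|+|q|\le C(K,R)$. To see this, fix $R'$ large in terms of $K$ and $R$, and let $P^*$ be a slope for \eqref{allfit} at $(0,R')$. Restricting to $(0,1)$ and comparing with $e$ by Lemma \ref{l:slope}, we see that $P^*$ has this form. In particular $|\pi_{P^*}(\eta_jx,t)|\le C\eta_j$ on $K$. By Lemma \ref{l:slope}(ii), $F_j$ is $C\eta_j^2$-flat at $((\eta_jx,t),R)$ with slope $P^*$. Lemma \ref{l:slope}(i) then proves the assertion.

By \eqref{tr1} and \eqref{tr2}, for $z\in K$ and $\eta_j^2|y|^2+s^2\le R^2$,
\begin{equation}\label{vj}
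|v_j(z+(y,s))-v_j(z)-p\cdot y-qs|\le3R+\frac{|y-sp|^2}R+O(\eta_j^2)(1+|y|^2).
\end{equation}
Since $v_j(0)=0$, taking $R$ large shows that $v_j$ is locally bounded, uniformly for large $j$. Taking $R$ small shows that
\[
\limsup_j\ \sup_{z\in K,\,|\zeta|\le\rho}|v_j(z+\zeta)-v_j(z)|\le3R+C(K,R)\rho\qquad(\rho\le R/2),
\]
which gives equicontinuity on compact sets. A subsequence therefore converges locally uniformly on $\R^{n+1}$ to a viscosity solution $v$ of $\cF_0[v]=0$. Passing to the limit in \eqref{vj}, we see that $v$ satisfies the hypothesis of Theorem \ref{t:OA2} at radius $R/2$ with $M=7$. Hence $v(y,s)=\bar p\cdot y+\bar qs$ for some $\bar p,\bar q$.

\smallskip
{\it Step 4: contradiction.} Let $\eta_j^2|y|^2+s^2\le1$. Then, uniformly in $(y,s)$,
\[
|v_j(y,s)-\bar p\cdot y-\bar qs|\le\tfrac12|y-s\bar p|^2+o(1).
\]
For $|y|$ larger than a fixed constant, this follows from \eqref{vj} with $z=0$ and $R=4$. For the remaining $y$, it follows from locally uniform convergence. By \eqref{tr1} and \eqref{tr2}, $F_j$ is $\eta_j^2/2$-flat at $(0,1)$ for large $j$. This contradicts $b(z_j,r_j)=\eta_j^2$.
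\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lim}]
Let $f_\ez\in C(\overline{T_\ez})$ be the infinity harmonic function with boundary values $t+\ez^2v(x/\ez,t)$; see \cite{J,ACJ}. By comparison, $|f_\ez-t|\le\ez^2$. Extend $f_\ez$ by $t$ outside $\overline{T_\ez}$, and put $w_\ez=(f_\ez)^\ez$. Then $|w_\ez|\le1$, $w_\ez=v$ on $\partial Z$, and $\cF_\ez[w_\ez]=0$ in the interior of $Z$.

\smallskip
{\it Step 1: $w_\ez\to v$ uniformly on $Z$.} Let $Z'$ be a compact neighborhood of $Z$ in the domain of $v$. Fix $\theta\in(0,1)$ and a large $\kappa$. Let $(z,z')\in Z'\times Z$, with $z=(x,t)$, maximize
\[
v(z)+\theta t^2-w_\ez(z')-\frac\kappa2|z-z'|^2 .
\]
Then $\kappa|z-z'|^2\le C(v)$, so $z$ is interior to $Z'$. Adding $\theta t^2$ does not change $\nabla_xv$, so $v+\theta t^2$ is a viscosity subsolution of $\cF_0=2\theta$.

Suppose that $z'$ is interior to $Z$, and put $(p,q)=\kappa(z-z')$. The theorem of sums \cite[Theorem 3.2]{CIL} gives matrices $X\le Y$, of norm at most $3\kappa$, such that
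\[
X[(p,1)]\ge2\theta,\qquad Y[(p,1+\ez^2q)]\le0 .
\]
Therefore $2\theta\le Y[(p,1)]-Y[(p,1+\ez^2q)]\le C(\kappa,v)\ez^2$, which is impossible for small $\ez$. Hence $z'\in\partial Z$ and $w_\ez(z')=v(z')$. It follows that
\[
\limsup_{\ez\to0}\ \max_Z(v-w_\ez)\le C\theta+\sup\big\{v(z)-v(z'):\ z,z'\in Z',\ \kappa|z-z'|^2\le C(v)\big\}.
\]
Now let $\kappa\to\infty$ and $\theta\to0$. The estimate for $w_\ez-v$ is symmetric.

\smallskip
{\it Step 2: the estimate.} Fix $r\in(0,1]$. By Lemma \ref{l:thin}, $f_\ez$ is $C_1\ez^2r^\gamma$-flat at $(0,r)$. It is also $2\ez^2/r$-flat there with slope $e$. By Lemma \ref{l:slope}(i), for small $\ez$ the first slope is $(\ez p,1+\ez^2q)$ with $|p|+|q|\le C(r)$. Letting $\ez\to0$ along a subsequence and using \eqref{tr1} and \eqref{tr2}, we find $p_r,q_r$ such that
\begin{equation}\label{final}
|v(z)-v(0)-p_r\cdot x-q_rt|\le C_1r^{1+\gamma}+\frac{|x-tp_r|^2}r\qquad(z\in Z,\ |t|\le r/2).
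\end{equation}
Taking $t=0$ and $|x|=r^{1+\gamma/2}$ gives $|p_1|\le C$, and $|p_r-p_{r'}|\le Cr^{\gamma/2}$ for $r/2\le r'\le r$. Hence $|p_r|\le C$ for all $r$.

Put $\sigma=\gamma/(2+\gamma)$. For $\rho$ below a dimensional constant, $r=\rho^{2/(2+\gamma)}$ satisfies $r\ge2\rho$, and \eqref{final} gives
\[
|v(z)-v(0)-p_r\cdot x-q_rt|\le C\rho^{1+\sigma}\qquad(|z|\le\rho).
\]
The slopes belonging to $\rho$ and $\rho/2$ thus differ by at most $C\rho^\sigma$. Summing over dyadic $\rho$, and using $|v|\le1$ at the largest scale, completes the proof.
\end{proof}

\end{document}
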